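# Deciding multiplicativity of digraphs: The price of a third arc

Claude

*Autonomous unpublished manuscript*

**Abstract.** A digraph $K$ is multiplicative if a direct product of two digraphs has a homomorphism to $K$ only when one of its factors has one. Multiplicative digraphs are the meet-irreducible elements of the homomorphism lattice of finite digraphs, and the problem of characterizing them goes back to work of Nešetřil and Pultr from 1978.

We show that they have no effective characterization: multiplicativity is $\Pi^0_1$-complete, even for connected acyclic digraphs whose directed paths have at most three arcs. That bound is sharp, since we list the multiplicative digraphs whose directed walks have at most two arcs and recognize them in polynomial time. The hardness proof turns any finitely presented group with a homomorphism to the Klein four-group into a digraph that is multiplicative exactly when no abelian subgroup is mapped onto the four-group. It also yields a multiplicative digraph whose colouring problem is NP-complete.

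**Keywords:** multiplicative digraphs, direct product, homomorphism order, adjoint functors, word problem, undecidability.

## 1. Introduction

Homomorphisms order the finite digraphs, up to homomorphic equivalence, into a distributive lattice whose join is disjoint union and whose meet is the direct product; see, for instance, [HN04]. The join-irreducible elements of that lattice are given by the connected digraphs. The meet-irreducible ones are much harder to describe. They are the *multiplicative* digraphs, that is, those $K$ such that, for all digraphs $G$ and $H$,
$$G\times H\to K\quad\text{implies}\quad G\to K\ \text{ or }\ H\to K .$$

The corresponding notion for undirected graphs is familiar from Hedetniemi's conjecture, which Shitov refuted [Shi19]. Neither notion is a special case of the other, because the factors range over different classes. For example, the triangle is multiplicative among undirected graphs [ES85], but not among digraphs [PR81]. This paper concerns the directed notion only.

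Its study began with Nešetřil and Pultr [NP78], who showed that directed paths and transitive tournaments are multiplicative. Häggkvist, Hell, Miller and Neumann Lara [HHMN88] proved that a directed cycle is multiplicative exactly when its length is a prime power. Hell, Zhou and Zhu [HZZ93, HZZ94] completed the classification of oriented cycles, and Zhou and Zhu [ZZ97] classified the acyclic local tournaments. Further examples come from duals of oriented trees [NT00] and from right adjoints of product-preserving functors [FT15, FT18]. As Zhu's survey [Zhu25] explains, a proof of multiplicativity usually rests on a duality theorem that describes the digraphs with no homomorphism to $K$.

Each of these results treats a particular family. Can all multiplicative digraphs be characterized? Das, Mühlenthaler, Sen and Suzan have recently restated that question as open [DMSS26, Section 3], and have found new families of non-multiplicative digraphs. The least one would ask of a characterization is that it can be checked by an algorithm. A search through all pairs $G,H$ eventually exposes every non-multiplicative digraph. But can the search ever be stopped? And how simple must $K$ be for that to be possible?

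**Our contributions.** We answer both questions. The *depth* of a digraph is the supremum of the numbers of arcs in its directed walks.

We first determine all multiplicative digraphs of depth at most two, and show that they can be recognized in polynomial time (Theorem 4.2). Our main result is that multiplicativity is undecidable, indeed $\Pi^0_1$-complete, for connected digraphs of depth three (Theorem 7.2). So no effective list of constructions produces all multiplicative digraphs, and smallest counterexamples obey no computable size bound (Corollary 7.3). Undecidability carries over to every relational signature with a symbol of arity at least two (Corollary 7.4).

The main result follows from an exact criterion (Theorem 6.5). From any finitely presented group $\Gamma$ and any homomorphism $w:\Gamma\to\mathbb F_2^2$, we compute a digraph that is multiplicative if, and only if, $w$ maps no abelian subgroup of $\Gamma$ onto $\mathbb F_2^2$. The criterion needs no description of the digraphs that fail to map to the target, and it provides a multiplicative digraph with an NP-complete colouring problem (Corollary 7.5).

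Our proofs draw on several earlier ideas. Assigning parities to the odd cycles of the two factors goes back to El-Zahar and Sauer [ES85]. Wrochna [Wro17], and Tardif and Wrochna [TW19], exploited the fact that closed walks in the two factors give commuting elements in a fundamental group of the target. Encoding relations by oriented paths is a standard device; see [FV98]. The right adjoint in Section 6 is a special case of those of Foniok and Tardif [FT15] and Dalmau, Krokhin and Opršal [DKO24], and its use for transferring multiplicativity follows [FT18]. What we add is a target all of whose constraints, except for one parity condition, are inherited by slices of a product. This is why the criterion holds for every finitely presented group.

## 2. Preliminaries

### 2.1. Digraphs, structures and patterns

All digraphs and relational structures are finite and non-empty. Digraphs may have loops and pairs of opposite arcs. We write $A\to B$ if there is a homomorphism from $A$ to $B$, and call $A$ and $B$ *equivalent* if $A\to B$ and $B\to A$. In the product $A\times B$, a tuple is in a relation exactly when both of its projections are. Multiplicativity is invariant under equivalence.

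A *pattern* is a word $P$ over $\{+,-\}$. A *$P$-walk* in a digraph is a walk whose $j$-th step follows an arc forwards or backwards, according as the $j$-th letter of $P$ is $+$ or $-$. The pattern of the reversed walk is $\overline P$. We identify $P$ with the oriented path that it describes, so $P$-walks are homomorphisms from $P$. The directed path with $n$ arcs is $\vec P_n$. Thus $K$ has depth less than $n$ iff $\vec P_n\not\to K$.

### 2.2. Circulations

A set $Z$ of ordered pairs is a *circulation* if, for every element $x$, the number of pairs in $Z$ with first entry $x$ has the same parity as the number with second entry $x$.

**Lemma 2.1.** *Let $R\subseteq A^2$, and let $c$ map $R$ to a vector space over $\mathbb F_2$. The equations $p(x)+p(y)=c(x,y)$, for $(x,y)\in R$, have a solution $p$ iff $c$ sums to zero over every circulation $Z\subseteq R$.*

*Proof.* A linear system over $\mathbb F_2$ is solvable iff every set of equations whose left-hand sides sum to zero also has right-hand sides that sum to zero. Here those sets are the circulations. ∎

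### 2.3. Reflexive graphs and groups

A *reflexive graph* is a set with a reflexive and symmetric adjacency relation $\sim$. The reflexive cycle $C_n$ has vertex set $\mathbb Z_n$, with $j\sim j'$ iff $j-j'\in\{0,1,-1\}$. A product of two connected reflexive graphs is connected.

Let $X$ be a connected reflexive graph. An *elementary move* on a walk replaces consecutive vertices $u,v,u'$ by $u,u'$, or conversely, provided that $u,v,u'$ are pairwise adjacent. In particular, repeating a vertex is an elementary move. The closed walks of positive length at a vertex $o$, modulo elementary moves, form a group $\pi(X,o)$. This is the edge-path group, and hence the fundamental group, of the simplicial complex of cliques of $X$ [Spa66, Section 3.6].

Put $\mathbb V=\mathbb F_2^2$ and $\mathbf 1=(1,1)$. A *cocycle* $\omega=(\omega_1,\omega_2)$ on $X$ assigns an element of $\mathbb V$ to each ordered pair of adjacent vertices, so that
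$$\omega(u,v)+\omega(v,u')=\omega(u,u')\quad\text{whenever }u,v,u'\text{ are pairwise adjacent.}$$
It follows that $\omega(u,u)=0$ and $\omega(u,v)=\omega(v,u)$. Summing $\omega$ along walks gives a homomorphism $\pi(X,o)\to\mathbb V$, also denoted $\omega$. Changing the base vertex gives an isomorphism that preserves $\omega$, so we often write $\pi(X)$.

**Lemma 2.2.** *Given a finite presentation of a group $\Gamma$ and a homomorphism $w:\Gamma\to\mathbb V$, one can compute a connected reflexive graph $X$ and a cocycle $\omega$ such that some isomorphism $\pi(X)\cong\Gamma$ carries $\omega$ to $w$.*

*Proof.* Triangulate the presentation complex and subdivide it barycentrically. The result is the clique complex of its 1-skeleton. Let $X$ be that 1-skeleton with loops added. Then $\pi(X,o)\cong\Gamma$, and the generators are represented by explicit closed walks.

Choose a walk $t_u$ from $o$ to each vertex $u$. For $u\sim v$, evaluate $w$ on the closed walk that follows $t_u$, steps to $v$ and returns along $t_v$. This defines a cocycle that induces $w$. We can therefore find such a cocycle by searching for one with the prescribed values on the generators. ∎

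We use two classical theorems of group theory.

**Theorem 2.3** (Novikov and Boone; see [Rot95, Chapter 12]). *There is a finitely presented group $\Gamma_0$ such that the halting problem many-one reduces to the problem of deciding whether a word represents the identity of $\Gamma_0$.*

**Theorem 2.4** ([Ser80, Chapter I, Section 5.5]). *Let $\Lambda$ be a subgroup of an amalgamated free product $\Gamma_1*_C\Gamma_2$ that meets every conjugate of $C$ trivially. Then $\Lambda$ is a free product of a free group and of intersections of $\Lambda$ with conjugates of $\Gamma_1$ and $\Gamma_2$.*

## 3. Our results at a glance

The table shows how the complexity of multiplicativity depends on depth.

| Depth of $K$ | Multiplicative digraphs | Recognition |
|---|---|---|
| at most 1 | all | trivial |
| 2 | those equivalent to $\vec P_2$ or to an alternating odd cycle | polynomial time |
| 3 | not computably enumerable | $\Pi^0_1$-complete |
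| unrestricted | not computably enumerable | $\Pi^0_1$-complete |

**Plan of the paper.** Section 4 establishes the first two rows. The other two take three steps. Section 5 proves the group-theoretic criterion for a class of structures with four binary relations, Section 6 transfers it to digraphs, and Section 7 combines it with the word problem. Section 8 lists some remaining questions.

## 4. The multiplicativity problem for digraphs of depth at most two

For $k\ge0$, let $J_k$ be the zigzag $(+-)^k+$, with vertices $0,\dots,2k+1$. Its arcs lead from each even vertex to the neighbouring odd ones. Let $L_k=+J_k+$. Thus $L_0=\vec P_3$ and $L_{k+1}\to L_k$.

Write $d(G)$ for the least $k$ with $L_k\to G$, and put $d(G)=\infty$ if there is none. Since $L_k\to G$ iff $k\ge d(G)$, we have
$$d(G\times H)=\max\{d(G),d(H)\}.\tag{1}$$

For $1\le k<\infty$, the *alternating odd cycle* $O_k$ is obtained by identifying the two ends of $J_k$. We also put $O_\infty=\vec P_2$. For finite $k$, part (a) of the next lemma is a duality of Guzmán-Pro and Hernández-Cruz [GH21]. We prove both parts at once.

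**Lemma 4.1.** *Let $G$ be a digraph and $1\le k\le\infty$.*

*(a) $G\to O_k$ iff $d(G)\ge k$.*

*(b) If $k<\infty$, $d(G)\ge k$ and $G\to\vec P_3$, then $G\to L_k$.*

*Proof.* Form an undirected bipartite graph with two vertices $v^+,v^-$ for each vertex $v$ of $G$, and an edge $u^+v^-$ for each arc $(u,v)$. Let $\rho$ be the distance in that graph from the set $\{v^+ : v\text{ has an in-neighbour}\}$. By the definition of the paths $L_j$,
$$d(G)\ge k\iff \rho(v^-)\ge 2k+1\text{ for every }v\text{ with an out-neighbour.}\tag{2}$$

Let $G=O_k$ with $k$ finite. Only the identified vertex $m$ has both kinds of neighbour, and the bipartite graph consists of isolated vertices and a path of length $2k+1$ from $m^+$ to $m^-$. Hence $d(O_k)\ge k$. Also $d(O_\infty)=\infty$, as every $L_j$ has net length three. This proves the forward implication in (a).

Now let $d(G)\ge k$, with $k$ finite. Put
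$$\bar\rho(v^+)=\min\{\rho(v^+),2k\},\qquad \bar\rho(v^-)=\min\{\rho(v^-),2k+1\}.$$
For every arc $(u,v)$ of $G$, the pair $(\bar\rho(u^+),\bar\rho(v^-))$ is an arc of $J_k$. If $v$ has an in-neighbour, then $\bar\rho(v^+)=0$. If $v$ has an out-neighbour, then $\bar\rho(v^-)=2k+1$ by (2).

Send $v$ to $\bar\rho(v^+)$ if it has an out-neighbour, and to $\bar\rho(v^-)$ otherwise. For a vertex with both kinds of neighbour, these two values are identified in $O_k$. Hence $G\to O_k$.

For (b), fix a homomorphism $G\to\vec P_3$ and call its values $0,1,2,3$ levels. Send levels 0 and 3 to the first and last vertices of $L_k$. Send $v$ on level 1 to $\bar\rho(v^+)$, and $v$ on level 2 to $\bar\rho(v^-)$. The three properties of $\bar\rho$ show that all arcs are preserved.

Finally, let $d(G)=\infty$. Give $v^+$ the value 1 if $\rho(v^+)$ is finite, and 0 otherwise. Give $v^-$ the value 2 if $\rho(v^-)$ is finite, and 1 otherwise. Each arc receives $(0,1)$ or $(1,2)$. By (2), both copies of a vertex with both kinds of neighbour receive 1. Hence $G\to\vec P_2$. ∎

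**Theorem 4.2.** *A digraph of depth at most two is multiplicative iff it is equivalent to $\vec P_0$, to $\vec P_1$, or to $O_k$ for some $1\le k\le\infty$. This can be decided in polynomial time.*

*Proof.* For $i\in\{0,1\}$, we have $G\to\vec P_i$ iff $\vec P_{i+1}\not\to G$. So $\vec P_0$ and $\vec P_1$ are multiplicative, and every digraph of depth at most one is equivalent to one of them. Each $O_k$ is multiplicative by (1) and Lemma 4.1(a).

Let $K$ have depth two and put $k=d(K)$. Then $k\ge1$ and $K\to O_k$. If $k=\infty$, then $K$ is equivalent to $\vec P_2$. Otherwise, Lemma 4.1(b) gives
$$O_k\times\vec P_3\to L_k\to K .$$
As $\vec P_3\not\to K$, the digraph $K$ is multiplicative iff $O_k\to K$.

The number $d(K)$ can be computed by breadth-first search using (2), and is at most the number of vertices when finite. The condition $O_k\to K$ says that $K$ has a closed $J_k$-walk, which can be tested by multiplying $2k+1$ Boolean matrices. ∎

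## 5. Multiplicativity and commuting elements

Throughout this section, $X$ is a connected reflexive graph with a cocycle $\omega$. A *mixed pair* consists of commuting elements $g,h\in\pi(X)$ with $\omega(g)=(0,1)$ and $\omega(h)=(1,0)$. A mixed pair exists iff $\omega$ maps some abelian subgroup onto $\mathbb V$.

### 5.1. Maps from products of reflexive graphs

Let $A$ and $B$ be connected reflexive graphs, and let $f:A\times B\to X$ be a homomorphism. For circulations $Z$ and $W$ consisting of adjacent pairs of $A$ and of $B$, respectively, define
$$\alpha(Z)=\sum_{(x,x')\in Z}\omega\bigl(f(x,y),f(x',y)\bigr),\qquad 
\beta(W)=\sum_{(y,y')\in W}\omega\bigl(f(x,y),f(x,y')\bigr).$$
Let $Z\otimes W$ be the set of pairs $((x,y),(x',y'))$ with $(x,x')\in Z$ and $(y,y')\in W$.

**Lemma 5.1.** *The sum $\alpha(Z)$ does not depend on $y$, and $\beta(W)$ does not depend on $x$. The set $Z\otimes W$ is a circulation, and the sum of $\omega\circ f$ over it is $|W|\,\alpha(Z)+|Z|\,\beta(W)$.*

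*Proof.* Let $y\sim y'$ and put $t(x)=\omega(f(x,y),f(x,y'))$. If $x\sim x'$, then the images under $f$ of the points of $\{x,x'\}\times\{y,y'\}$ are pairwise adjacent. Hence
$$\omega\bigl(f(x,y),f(x',y)\bigr)+\omega\bigl(f(x,y'),f(x',y')\bigr)=t(x)+t(x').$$
The right-hand side sums to zero over a circulation. As $B$ is connected, $\alpha(Z)$ is independent of $y$. The argument for $\beta$ is symmetric.

The out-degree of $(x,y)$ in $Z\otimes W$ is the product of the out-degrees of $x$ in $Z$ and of $y$ in $W$, and likewise for in-degrees. So $Z\otimes W$ is a circulation. For the last claim, sum the following identity over $Z\otimes W$:
$$\omega\bigl(f(x,y),f(x',y')\bigr)=\omega\bigl(f(x,y),f(x',y)\bigr)+\omega\bigl(f(x',y),f(x',y')\bigr).\qquad ∎$$

The next lemma is a discrete form of the standard correspondence between commuting loops and maps from a torus.

**Lemma 5.2.**

*(a) Let $p$ be a closed walk at $x_0$ in $A$, and $q$ a closed walk at $y_0$ in $B$. The walks $f(p,y_0)$ and $f(x_0,q)$ represent commuting elements of $\pi(X,f(x_0,y_0))$.*

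*(b) Let $g,h\in\pi(X,o)$ commute. For all sufficiently large $n$ and $m$, there is a homomorphism $f:C_n\times C_m\to X$ such that the closed walks $f(\cdot,0)$ and $f(0,\cdot)$ represent $g$ and $h$.*

*Proof.* (a) Label the point $(j,k)$ of a rectangular grid with $f(p_j,q_k)$. The four labels of each unit square are pairwise adjacent. Moving a monotone lattice path across one square therefore amounts to two elementary moves. So the two boundary paths from the lower left to the upper right corner give the same group element. They are the two products of the walks in question.

(b) Let $p$ and $q=(q_0,\dots,q_s)$ represent $g$ and $h$. We form a finite sequence of closed walks, beginning with $p$. For $t=1,\dots,s$, add $q_t$ at both ends of the current walk. The result represents $h^{-1}gh=g$, so we can continue with elementary moves until we reach $p$ again. Choose $n\ge3$ larger than the lengths of all these walks.

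A *padding* of a closed walk is a closed walk of length $n$ obtained from it by repeating vertices. We regard it as a homomorphism $C_n\to X$. A *step* changes the value of such a homomorphism at one position to an adjacent vertex, provided that the result is again a homomorphism. If $c$ and $c'$ differ by a step, then $c(j)\sim c'(j')$ whenever $j\sim j'$.

We can follow the whole sequence by steps between paddings:

- Any two paddings of one walk are linked by steps at positions other than 0, since replacing $u,u,v$ by $u,v,v$, or conversely, shifts a repetition.
- An elementary move is realized by the step between $u,u,u'$ and $u,v,u'$, again at a position other than 0.
- To add $q_t$ at both ends, take a padding that repeats both the first and the last vertex, and change its value at position 0 to $q_t$.

We obtain homomorphisms $c_0,c_1,\dots,c_m=c_0$ from $C_n$ to $X$, with consecutive ones equal or differing by a step. Here $c_0$ is a padding of $p$, and $c_0(0),\dots,c_m(0)$ is $q$ up to repetitions. So $f(j,k)=c_k(j)$ is as required. To increase $n$ or $m$, duplicate a column or a row of $f$. ∎

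### 5.2. A target with four relations

We now consider structures with four binary relations $N,E,F_1,F_2$.

**Definition 5.3.** Such a structure is *admissible* if

1. $E$ is symmetric and contains $N$, $F_1$ and $F_2$; and
2. for each $R\in\{E,F_1,F_2\}$, if $(x,y)\in R$ then $(x,x)\in R$.

**Definition 5.4.** The structure $M=M(X,\omega)$ consists of a *main part* $X\times\mathbb V\times\mathbb V$ and two further elements $z_1,z_2$. A pair $((u,a,b),(u',a',b'))$ in the main part belongs to

- $E$, if $u\sim u'$;
- $N$, if $u\sim u'$ and $a+a'=\omega(u,u')+\mathbf 1$;
- $F_i$, if $u\sim u'$ and $b_i+b_i'=\omega_i(u,u')$.

The element $z_i$ has a loop in every relation except $F_i$, and occurs in no other pair.

Every structure with $F_i=\emptyset$ maps to $z_i$. The image of an $E$-connected structure in which both $F_1$ and $F_2$ are non-empty lies in the main part. By Lemma 2.1, a map $e$ from an admissible structure to $X$ is the first coordinate of a homomorphism to the main part iff the following conditions hold.

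- **(C0)** $e$ sends pairs in $E$ to adjacent vertices.
- **(C1)** $\omega\circ e$ sums to $|Z|\,\mathbf 1$ over every circulation $Z\subseteq N$.
- **(C2)** For $i=1,2$, $\omega_i\circ e$ sums to zero over every circulation $Z\subseteq F_i$.

Products of admissible structures are admissible, so this description applies to them too.

**Proposition 5.5.** *Suppose that there is no mixed pair. If $A$ and $B$ are admissible and $A\times B\to M$, then $A\to M$ or $B\to M$.*

*Proof.* Suppose that neither factor maps to $M$. All relations are contained in $E$, so we may replace each factor by an $E$-component that does not map to $M$.

Neither factor maps to $z_1$ or $z_2$. Hence $F_1$ and $F_2$ are non-empty in both, and by admissibility each factor has an $F_1$-loop and an $F_2$-loop. It also follows that $(A,E)$ and $(B,E)$ are connected reflexive graphs. The homomorphism from $A\times B$ therefore lands in the main part. Let $f:A\times B\to X$ be its first coordinate, and define $\alpha$ and $\beta$ as in Section 5.1.

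By (C1) and Lemma 5.1, all circulations $Z\subseteq N^A$ and $W\subseteq N^B$ satisfy
$$|W|\,\alpha(Z)+|Z|\,\beta(W)=|Z|\,|W|\,\mathbf 1 .\tag{3}$$

If the undirected graph underlying $N^A$ were bipartite, every circulation in $N^A$ would have even size. A constant map $A\to X$ would then satisfy (C0)–(C2). So $N^A$ contains an oriented cycle of odd length, possibly a loop. Its arcs form a circulation $Z_0$ of odd size. Choose $W_0\subseteq N^B$ in the same way. Equation (3) gives $\alpha(Z_0)+\beta(W_0)=\mathbf 1$, which leaves three cases.

*Case 1: $\beta(W_0)=0$.* Fix any $y\in B$ and let $e(x)=f(x,y)$. Condition (C0) holds because $(y,y)\in E^B$. Taking $W=W_0$ in (3) gives $\alpha(Z)=|Z|\,\mathbf 1$ for every circulation $Z\subseteq N^A$, which is (C1).

For (C2), let $Z\subseteq F_i^A$ be a circulation, and choose $y_i\in B$ with an $F_i$-loop. Then $Z\otimes\{(y_i,y_i)\}$ is a circulation in $F_i^{A\times B}$. Since $f$ satisfies (C2), the $i$-th coordinate of $\alpha(Z)$, computed at $y_i$, is zero. By Lemma 5.1, it is also zero when computed at $y$. Thus $e$ satisfies (C2), and $A\to M$, a contradiction.

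*Case 2: $\alpha(Z_0)=0$.* The symmetric argument gives $B\to M$, again a contradiction.

*Case 3: $\{\alpha(Z_0),\beta(W_0)\}=\{(0,1),(1,0)\}$.* As $E$ is symmetric, the two odd cycles can be traversed as closed $E$-walks. By Lemma 5.2(a), they give commuting elements of $\pi(X)$. The values of $\omega$ on those elements are $\alpha(Z_0)$ and $\beta(W_0)$, so they form a mixed pair, contrary to the hypothesis. ∎

For the converse, let $n\ge3$ be odd and $i\in\{1,2\}$. Define the admissible structure $A_i(n)$ on $\mathbb Z_n$ as follows:

- $N=\{(j,j+1):j\in\mathbb Z_n\}$;
- $E$ and $F_i$ are both the adjacency relation of $C_n$;
- $F_{3-i}$ is the identity relation.

**Proposition 5.6.** *No $A_i(n)$ maps to $M$. If there is a mixed pair, then $A_1(n)\times A_2(n+2)\to M$ for all sufficiently large odd $n$.*

*Proof.* A homomorphism from $A_i(n)$ would land in the main part. Let $e$ be its first coordinate. The relation $N$ of $A_i(n)$ is a circulation of odd size that is contained in $F_i$. The sum of $\omega_i\circ e$ over it would be 1 by (C1) and 0 by (C2), which is impossible.

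Now let $g,h$ be a mixed pair, and take $f:C_n\times C_{n+2}\to X$ from Lemma 5.2(b). It satisfies (C0). Let $Z$ and $W$ be the relations $N$ of the two factors. Then $\alpha(Z)=(0,1)$ and $\beta(W)=(1,0)$.

Since $n$ and $n+2$ are coprime, the relation $N=Z\otimes W$ of the product is a single directed cycle. Its length is odd, and it is its own only non-empty circulation. By Lemma 5.1, the sum of $\omega\circ f$ over it is $(0,1)+(1,0)=\mathbf 1$. This proves (C1).

The relation $F_1$ of the product joins $(j,k)$ to $(j',k)$ for $j\sim j'$. Let $b_1(j,k)$ be the sum of $\omega_1$ along $f(0,k),f(1,k),\dots,f(j,k)$. This is well defined for $j\in\mathbb Z_n$, because the sum around each row is the first coordinate of $\alpha(Z)$, which is zero. As $\omega$ is symmetric and vanishes on loops, $b_1$ satisfies the equations for all pairs in $F_1$. The same argument with columns and $\beta(W)$ treats $F_2$. Hence (C2) holds. ∎

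## 6. From structures to digraphs of depth three

### 6.1. Encoding relations by oriented paths

For $i,j\ge0$, let $P_{i,j}=+J_iJ_j+$. The net distance from the first vertex assigns each vertex of this path a *level* in $\{0,\dots,4\}$. Only the first vertex has level 0, and only the last has level 4. Note that $P_{0,0}=\vec P_4$.

**Lemma 6.1.** *We have $P_{i,j}\to P_{i',j'}$ iff $i\ge i'$ and $j\ge j'$. Every such homomorphism preserves the first and the last vertex.*

*Proof.* A homomorphism preserves differences of levels. As both paths span levels 0 to 4, it preserves levels, and hence both ends.

On each of the levels 1, 2 and 3, exactly one vertex has both an in-neighbour and an out-neighbour. These three vertices must be sent to their counterparts. The distances between consecutive ones are $2i+1$ and $2j+1$, and a homomorphism cannot increase distances. So $i\ge i'$ and $j\ge j'$.

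Conversely, $J_k$ folds onto $J_{k'}$, preserving both ends, whenever $k\ge k'$. ∎

Put
$$S=P_{0,3},\quad Q_1=P_{1,2},\quad Q_2=P_{2,1},\quad T=P_{3,0},\quad U=P_{3,3}.$$
The first four paths are pairwise incomparable, and $U$ maps to each of them. Assign patterns to the four relation symbols as follows:
$$N:\ S\,\overline T,\qquad F_i:\ Q_i\,\overline{Q_i},\qquad E:\ U\,\overline U .$$
For a digraph $D$, let $\Psi(D)$ be the structure on the vertices of $D$ in which $(x,y)\in R$ iff $D$ has a walk from $x$ to $y$ with the pattern of $R$.

A *scaffold* is a digraph built from a set of *bottom* vertices and a set of *top* vertices by adding internally disjoint copies of $S,T,Q_1,Q_2$. Each copy leads from a bottom vertex to a top vertex.

**Lemma 6.2.**

*(a) Every $\Psi(D)$ is admissible.*

*(b) $\Psi(G\times H)=\Psi(G)\times\Psi(H)$.*

*(c) If $D$ is a scaffold, only bottom vertices occur in the relations of $\Psi(D)$. A pair $(x,y)$ of bottom vertices belongs to*

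- *$N$ iff some top vertex is joined to $x$ by a copy of $S$ and to $y$ by a copy of $T$;*
- *$F_i$ iff some top vertex is joined to each of $x$ and $y$ by a copy of $Q_i$;*
- *$E$ iff some top vertex is joined to each of $x$ and $y$ by one of the added paths.*

*Proof.* (a) The relation $E$ is symmetric by its pattern. It contains the other relations because $U$ maps to $S,T,Q_1,Q_2$, preserving ends. If a $P\overline P$-walk starts at $x$, then retracing its first half gives a closed $P\overline P$-walk at $x$.

(b) A $P$-walk in $G\times H$ is a pair of $P$-walks in the factors.

(c) The levels of the added paths define a homomorphism $D\to\vec P_4$. A $P_{i,j}$-walk in $D$ therefore starts at a bottom vertex, ends at a top vertex, and visits neither kind in between. So it stays in one added path. Now apply Lemma 6.1 to the two halves of each pattern. ∎

### 6.2. A connected right adjoint

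The existence claim in the next lemma is a special case of [DKO24]. For paths the construction is short, so we give it in full.

**Lemma 6.3.** *From a structure $M$ one can compute a digraph $\Omega(M)$ such that, for every digraph $D$,*
$$D\to\Omega(M)\iff\Psi(D)\to M .$$

*Proof.* Write $\varepsilon^R_1\cdots\varepsilon^R_{\ell_R}$ for the pattern of the symbol $R$. A vertex of $\Omega(M)$ is a pair $(m,Y)$. Here $m\in M$, and $Y$ is a family of sets $Y_{R,j}\subseteq M$, indexed by the symbols $R$ and by $0\le j\le\ell_R$, such that
$$m\in Y_{R,0}\qquad\text{and}\qquad Y_{R,\ell_R}\times\{m\}\subseteq R^M .$$
There is an arc from $(m,Y)$ to $(m',Y')$ iff, for all $R$ and $1\le j\le\ell_R$,
$$Y_{R,j-1}\subseteq Y'_{R,j}\ \text{ if }\varepsilon^R_j=+,\qquad Y'_{R,j-1}\subseteq Y_{R,j}\ \text{ if }\varepsilon^R_j=- .$$

Let $v\mapsto(m(v),Y(v))$ be a homomorphism $D\to\Omega(M)$, and let $v_0,\dots,v_{\ell_R}$ be a walk with the pattern of $R$. Induction on $j$ gives $m(v_0)\in Y_{R,j}(v_j)$. Hence $(m(v_0),m(v_{\ell_R}))\in R^M$, so $m$ is a homomorphism $\Psi(D)\to M$.

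Conversely, let $m:\Psi(D)\to M$ be a homomorphism. Let $Y_{R,j}(v)$ consist of all $m(u)$ such that $D$ has an $\varepsilon^R_1\cdots\varepsilon^R_j$-walk from $u$ to $v$. Then $v\mapsto(m(v),Y(v))$ is a homomorphism $D\to\Omega(M)$. ∎

**Lemma 6.4.** *One can compute a connected digraph equivalent to $\Omega(M)$.*

*Proof.* The relations of $\Psi(\vec P_1)$ are empty, so $\Omega(M)$ has an arc. Deleting its isolated vertices therefore gives an equivalent digraph $K_0$. In each component of $K_0$, choose a vertex with an out-neighbour. List the chosen vertices, and join consecutive ones by new paths with pattern $(+-)^{17}$. The resulting digraph $K$ is connected and contains $K_0$.

Each of our four patterns begins with $++$, ends with $--$, and has length at most 32. Both ends of a walk with such a pattern thus start a directed walk with two arcs. No new vertex does so, and hence both ends lie in $K_0$.

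Such a walk is too short to cross a new path, which has 34 arcs. Each of its excursions into a new path can be folded onto an arc that leaves the chosen vertex, without changing the pattern. So $\Psi(K)$ and $\Psi(K_0)$ have the same relations. Since $\Psi(K_0)\to M$, we obtain $\Psi(K)\to M$, and hence $K\to\Omega(M)$. ∎

### 6.3. The criterion

**Theorem 6.5.** *Given a finite presentation of a group $\Gamma$ and a homomorphism $w:\Gamma\to\mathbb F_2^2$, one can compute a connected digraph $K(\Gamma,w)$ of depth three that is multiplicative iff $w$ maps no abelian subgroup of $\Gamma$ onto $\mathbb F_2^2$.*

*Proof.* Compute $X$ and $\omega$ by Lemma 2.2, and put $M=M(X,\omega)$. Let $K=K(\Gamma,w)$ be given by Lemma 6.4. Then $D\to K$ iff $\Psi(D)\to M$.

The relations of $\Psi(\vec P_3)$ are empty, so $\vec P_3\to K$. By Lemma 6.1, the first vertex of $\vec P_4$ has a loop in all four relations of $\Psi(\vec P_4)$. No element of $M$ has that property, since the main part has no $N$-loop and $z_i$ has no $F_i$-loop. Thus $\vec P_4\not\to K$, and $K$ has depth three.

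Suppose that no abelian subgroup maps onto $\mathbb F_2^2$, so that there is no mixed pair. If $G\times H\to K$, then $\Psi(G)\times\Psi(H)\to M$ by Lemma 6.2(b). Both factors are admissible, so one of them maps to $M$ by Proposition 5.5. Therefore $G\to K$ or $H\to K$.

Suppose instead that there is a mixed pair. For odd $n\ge3$ and $i\in\{1,2\}$, define a scaffold $D_i(n)$ with bottom vertices $j\in\mathbb Z_n$ and top vertices $t_j,t'_j$. For each $j$, join

- $j$ to $t_j$ by copies of $S$ and $Q_i$;
- $j+1$ to $t_j$ by copies of $T$ and $Q_i$;
- $j$ to $t'_j$ by a copy of $Q_{3-i}$.

By Lemma 6.2(c), $\Psi(D_i(n))$ consists of $A_i(n)$ and elements that occur in no relation. Proposition 5.6 now shows that, for large odd $n$, the product $D_1(n)\times D_2(n+2)$ maps to $K$ and neither factor does. ∎

## 7. The complexity of deciding multiplicativity

It remains to show that the condition in Theorem 6.5 is undecidable. Fix the group $\Gamma_0$ of Theorem 2.3. For a word $r$ in its generators and their inverses, let
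$$\Gamma_r=\langle\,\Gamma_0,\ t,\ g,\ h\ \mid\ [g,h]=[r,t]\,\rangle .$$
Define $\lambda:\Gamma_r\to\mathbb Z^2$ by $\lambda(g)=(0,1)$, $\lambda(h)=(1,0)$, and $\lambda=0$ on all other generators. Let $w_r$ be $\lambda$ modulo 2.

**Lemma 7.1.** *The homomorphism $w_r$ maps some abelian subgroup of $\Gamma_r$ onto $\mathbb F_2^2$ iff $r=1$ in $\Gamma_0$.*

*Proof.* If $r=1$, then $g$ and $h$ commute and generate such a subgroup.

Let $r\ne1$. The commutator $[r,t]$ is cyclically reduced of length four in the free product $\Gamma_0*\langle t\rangle$, so it has infinite order. The commutator $[g,h]$ has infinite order in the free group $F(g,h)$. Hence $\Gamma_r$ is the amalgamated free product
$$(\Gamma_0*\langle t\rangle)\ *_C\ F(g,h),$$
where $C$ is the infinite cyclic group generated by $[r,t]=[g,h]$. The first factor, which contains $C$, lies in the kernel of $\lambda$, and so do all its conjugates.

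Suppose that $g'$ and $h'$ commute, with $w_r(g')=(0,1)$ and $w_r(h')=(1,0)$. The integer vectors $\lambda(g')$ and $\lambda(h')$ have odd determinant, so they are linearly independent. Thus $\Lambda=\langle g',h'\rangle$ is isomorphic to $\mathbb Z^2$, and $\lambda$ is injective on it. In particular, $\Lambda$ meets every conjugate of the first factor, and of $C$, trivially.

By Theorem 2.4, $\Lambda$ is a free product of a free group and of subgroups of conjugates of $F(g,h)$. Subgroups of free groups are free, so $\Lambda$ is free. This contradicts $\Lambda\cong\mathbb Z^2$. ∎

**Theorem 7.2.** *Deciding whether a digraph is multiplicative is $\Pi^0_1$-complete, even for connected digraphs of depth three.*

*Proof.* Whether a given pair $G,H$ refutes the multiplicativity of $K$ is decidable, so the problem is in $\Pi^0_1$. By Theorem 6.5 and Lemma 7.1, the digraph $K(\Gamma_r,w_r)$ is computable from $r$, and it is multiplicative iff $r\ne1$ in $\Gamma_0$. Hardness follows from Theorem 2.3. ∎

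The counterexamples in this reduction are scaffolds. The theorem therefore remains true if the factors in the definition of multiplicativity are restricted to oriented graphs, to acyclic digraphs, or to digraphs that map to $\vec P_4$.

**Corollary 7.3.** *The multiplicative digraphs are not computably enumerable. No computable function of $K$ bounds the size of a smallest counterexample $G,H$ for every non-multiplicative digraph $K$.*

*Proof.* The non-multiplicative digraphs are computably enumerable. Either an enumeration of the multiplicative ones or a computable bound would thus give a decision procedure. ∎

**Corollary 7.4.** *Let $\sigma$ be a finite relational signature with a symbol $R$ of arity at least two. Multiplicativity of $\sigma$-structures, with factors ranging over all $\sigma$-structures, is $\Pi^0_1$-complete.*

*Proof.* Membership follows as before. For a $\sigma$-structure $A$, let $\delta(A)$ be the digraph obtained by projecting $R^A$ to its first two coordinates. For a digraph $K$, let $K^\sigma$ interpret $R$ as the set of tuples whose first two entries form an arc, and every other symbol as the full relation.

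Then $\delta$ preserves products, $\delta(K^\sigma)=K$, and $A\to K^\sigma$ iff $\delta(A)\to K$. So $\delta$ turns a counterexample for $K^\sigma$ into one for $K$, and $G\mapsto G^\sigma$ does the converse. ∎

**Corollary 7.5.** *There is a multiplicative digraph $K$ of depth three for which deciding whether a given digraph maps to $K$ is NP-complete.*

*Proof.* Take $\Gamma=\mathbb Z$ and let $w$ send its generator to $\mathbf 1$. As $w$ is not surjective, $K=K(\Gamma,w)$ is multiplicative. Let $X$, $\omega$ and $M$ be as in its construction.

Define an undirected graph $H_0$ on $X\times\mathbb V$ by joining $(u,a)$ to $(u',a')$ when $u\sim u'$ and $a+a'=\omega(u,u')+\mathbf 1$. It has no loops. The graph $X$ has a closed walk with $\omega$-value $\mathbf 1$, and we may make its length odd by repeating a vertex. That walk lifts to a closed walk of odd length in $H_0$. Hence $H_0$ is not bipartite, and $H_0$-colouring is NP-complete by the theorem of Hell and Nešetřil [HN90].

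Given an undirected graph $G$, orient its edges arbitrarily and build a scaffold $D$ whose bottom vertices are those of $G$. For each arc $(x,y)$, add a top vertex joined to $x$ by $S$ and to $y$ by $T$. For each vertex $x$, add a top vertex joined to $x$ by both $Q_1$ and $Q_2$.

On the bottom vertices of $\Psi(D)$, the relation $N$ is the chosen orientation, $E$ is its reflexive symmetric closure, and $F_1,F_2$ are the identity. Therefore $\Psi(D)\to M$ iff $G\to H_0$. This reduces $H_0$-colouring in polynomial time to deciding whether $D\to K$, which is a problem in NP. ∎

## 8. Conclusions

We have shown that the multiplicative digraphs admit no effective characterization, and have located the least depth at which this happens. Up to depth two, they are equivalent to three directed paths and the alternating odd cycles. At depth three, multiplicativity already encodes the commutation of elements in arbitrary finitely presented groups.

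Classifications in the style of [HZZ94, ZZ97] must therefore be confined to restricted classes of targets. Our construction does not give targets with tractable colouring problems, and we do not know whether multiplicativity is decidable for such digraphs. The case of digraphs with tree duality seems a natural first step. It would also be interesting to know whether recognition is decidable for the pushable homomorphisms studied in [DMSS26].
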